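\documentclass[leqno,12pt]{article}

\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\tG}{\widetilde G}

\title{Uniqueness in Schiffer's inverse obstacle problem for generic wave numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a sound-soft obstacle in $\R^d$, where $d\geq 3$ is odd. It is illuminated by a
plane wave of fixed direction and of wave number $k$. We prove that, for every $k>0$ outside
a set of zero logarithmic capacity, the far-field pattern of this single wave distinguishes
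$K$ from all other obstacles. Nothing is assumed about the size, the number of components or
the trapped rays of the obstacles. Lipschitz bodies and screens are allowed.
\end{abstract}

\noindent
{\bf Classification AMS 2020}: 35R30, 35P25, 32U05.

\section{Introduction} \label{s:intro}

Let $K$ be a compact subset of $\R^d$, where $d\geq 3$ is odd, and let $G:=\R^d\setminus K$.
We call $K$ {\it an obstacle} if $G$ is connected and every point of $\partial G$ is regular
for the Dirichlet problem in $G$. The second condition holds for finite unions of Lipschitz
bodies and Lipschitz screens. This paper deals with the recovery of $K$ from the scattering
of one plane wave. Background on the question can be found in
\cite{ColtonKress,LaxPhillips}.

Fix a unit vector $\omega\in\R^d$. For $k>0$, {\it the total field} of $K$ is the unique
solution $u=e^{ik\omega\cdot x}+v$ of $(\Delta+k^2)u=0$ in $G$ such that
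$\varphi u\in H^1_0(G)$ for all $\varphi\in C_c^\infty(\R^d)$ and such that $v$ satisfies
Sommerfeld's radiation condition. We have
$$v(r\theta)=e^{ikr}r^{-(d-1)/2}\big(F_K(k,\theta)+o(1)\big)
\quad\mbox{as}\quad r\to\infty.$$
The function $F_K(k,\cdot)$ on the unit sphere is {\it the far-field pattern}. Schiffer's
problem asks whether this function, known for one $k$ and one $\omega$, determines $K$.

Schiffer proved uniqueness when infinitely many incident waves are used, see
\cite{ColtonKress,LaxPhillips}. With one wave, the known results need a priori information.
Colton and Sleeman \cite{ColtonSleeman} treated obstacles which are small compared with the
wavelength. Stefanov and Uhlmann \cite{StefanovUhlmann} treated obstacles close to a given
one, see also Gintides \cite{Gintides}. Uniqueness also holds among balls \cite{Liu}, among
polyhedra \cite{AlessandriniRondi,ChengYamamoto,LiuZou} and among obstacles with nowhere
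analytic boundary \cite{HNS}. Without such information the answer is negative:
counterexamples were found very recently, see Yin \cite{Yin} for the plane and \cite{Non}.

Our main theorem says that, for any given obstacle, uniqueness can fail only at very
special wave numbers.

\begin{theorem} \label{t:main_1}
Let $K$ be an obstacle in $\R^d$, with $d\geq3$ odd, and let $\omega$ be a unit vector.
There is a set $E\subset(0,\infty)$, polar in $\C$, with the following property. If
$k\in(0,\infty)\setminus E$ and if $K'$ is any obstacle such that
$F_{K'}(k,\cdot)=F_K(k,\cdot)$, then $K'=K$.
\end{theorem}

A polar set has zero logarithmic capacity, and hence Hausdorff dimension 0, see
\cite{Ransford}. So one wave whose frequency is drawn from an absolutely continuous
distribution determines $K$ with probability 1. By scaling, when $k$ and $\omega$ are
prescribed, almost every dilate of every obstacle is determined by its far-field pattern.

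The essential point is that $E$ does not depend on $K'$. For a fixed pair of distinct
Lipschitz bodies, Schiffer's argument shows that the patterns agree only for a discrete set
of $k$. In Theorem \ref{t:main_1}, the competitor $K'$ may be chosen after $k$, and there
are uncountably many competitors.

For one of the two inclusions, we obtain a countable exceptional set.

\begin{theorem} \label{t:main_2}
Let $K$ and $\omega$ be as above. The following properties hold for all $k>0$ outside a
countable set.
\begin{enumerate}
\item[{\rm (a)}] The zero set of the total field in $G$ has dimension at most $d-2$.
\item[{\rm (b)}] Every obstacle $K'$ such that $F_{K'}(k,\cdot)=F_K(k,\cdot)$ is contained
in $K$.
\item[{\rm (c)}] If moreover $G$ has Lipschitz boundary and no non-empty open subset of
$\partial G$ is a real analytic hypersurface, then $K'=K$.
\end{enumerate}
\end{theorem}

Theorem \ref{t:main_2} is proved in Section \ref{s:zeros} and Theorem \ref{t:main_1} in
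Section \ref{s:generic}. The boundary of a competitor is a nodal hypersurface of the total
field $u_k$, or of its continuation into $K$. The main difficulty is to exclude nodal
hypersurfaces which move with $k$. There is no local obstruction to them: in $\R^3$, the
solution $\|x\|^{-1}\sin k(\|x\|-1)$ vanishes on the unit sphere and on a family of moving
spheres.

We complexify both $x$ and $k$. Since $u_{-k}=\overline{u_k}$ for real $k$, a moving nodal
hypersurface gives a complex hypersurface on which $u_k$ and $u_{-k}$ both vanish. Using the
form of the incident wave, we show that this hypersurface avoids, for all $k\in\C$, a fixed
open set of points $x$ far behind the obstacle. This is the new step, see Lemma
\ref{l:key} and Proposition \ref{p:vertical}. We then use two classical principles, which go
back to Hartogs and Lelong, see \cite{LelongGruman}. The first shows that such a
hypersurface does not move. The second shows that the domain of continuation of $u_k$ is the
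same for all $k$ outside a polar set. Both rest on plurisubharmonic functions, which
Christiansen \cite{Christiansen} used earlier in scattering theory to count resonances.

Our proof needs the resolvent to be meromorphic on $\C$, so it does not cover even
dimensions. We also do not know whether $E$ can always be chosen countable.

\medskip
\noindent
{\bf Notation and convention.} We write $\B(x,r)$ for open balls in $\R^d$ and $\D(r)$ for
the open disc of center 0 and radius $r$ in $\C$, with $\D(\infty):=\C$. For complex vectors,
$z\cdot z':=\sum z_jz'_j$ is bilinear and $\|z\|$ is the Hermitian norm. Square roots are
principal. The constant $-\infty$ counts as a plurisubharmonic (p.s.h.) function. A subset of
$\C$ is {\it polar} if some subharmonic function, not identically $-\infty$, equals $-\infty$
on it. Countable unions of polar sets are polar. A {\it hypersurface} of a complex manifold
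is a closed set, possibly empty, which is locally the zero set of a non-zero holomorphic
function. A subset of a real analytic manifold {\it has dimension at most $m$} if it is
covered by countably many real analytic submanifolds of dimension at most $m$. The sign
$\lesssim$ hides constants which depend only on $d$ and $K$.

\section{Some consequences of Liouville's theorem} \label{s:liouville}

This section contains the two principles mentioned in the Introduction, in the form that we
need. For analytic sets we refer to Chirka \cite{Chirka}, and for subharmonic functions to
Ransford \cite{Ransford}.

\begin{lemma} \label{l:radius}
Let $M$ be a connected complex manifold and let $0<R\leq\infty$. Let $Z$ be a hypersurface of
$M\times\D(R)$ disjoint from $M\times\{0\}$. For $z\in M$, denote by $r(z)\in(0,R]$ the
largest $r$ such that $\{z\}\times\D(r)$ is disjoint from $Z$. Then $-\log r$ is p.s.h.\ on
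$M$.
\end{lemma}
\proof
As $Z$ is closed, $-\log r$ is upper semi-continuous. We check the local sub-mean inequality
at a point $z_0$. It is clear if $r(z_0)=R$. Otherwise, choose $(z_0,t_0)\in Z$ with
$|t_0|=r(z_0)$. The fiber of $Z$ over $z_0$ is an analytic subset of $\D(R)$ which misses 0,
so it is discrete. By the Weierstrass preparation theorem, $Z$ is given near $(z_0,t_0)$ by a
monic polynomial in $t$ whose roots $t_1(z),\ldots,t_m(z)$ are all equal to $t_0$ at $z_0$.
The function $-\frac1m\log|t_1(z)\cdots t_m(z)|$ is pluriharmonic near $z_0$. It is at most
$-\log r(z)$, with equality at $z_0$. This gives the sub-mean inequality.
\endproof

\begin{lemma} \label{l:vertical}
Let $M$ be a connected complex manifold and let $Z$ be a hypersurface of $M\times\C$. Assume
that $Z$ is disjoint from $M'\times\C$ for some non-empty open set $M'\subset M$. Then
$Z=Z_0\times\C$ for some subset $Z_0$ of $M$.
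\end{lemma}
\proof
For $k\in\C$, the slice $Z_k:=\{z:\ (z,k)\in Z\}$ is a proper analytic subset of $M$. So
$M\setminus Z_k$ is connected. Apply Lemma \ref{l:radius} on this manifold, with $R=\infty$
and with $k$ as the origin of $\C$. The p.s.h.\ function $-\log r$ equals $-\infty$ on $M'$,
hence everywhere. This means that $Z\subset Z_k\times\C$. Since $k$ is arbitrary, all the
slices are equal.
\endproof

Let $O$ be an open subset of $\R^d$. We call {\it entire family} on $O$ a continuous function
$U(x,k)$ on $O\times\C$ which is entire in $k$ and satisfies $(\Delta+k^2)U(\cdot,k)=0$ for
every $k$. Since $d$ is odd, the outgoing fundamental solution of $-\Delta-k^2$ has the form
\begin{equation} \label{e:Gamma}
\Gamma_k(x)=e^{ik\|x\|}\|x\|^{2-d}P(k\|x\|),
\end{equation}
where $P$ is a polynomial of degree $(d-3)/2$, see \cite[Th.~3.3]{DZ}. If
$\varphi\in C_c^\infty(O)$ equals 1 near a point $x_0$, then
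$\varphi U=-\Gamma_k*([\Delta,\varphi]U)$. Hence $U$ extends holomorphically to
$O'\times\C$ for some neighbourhood $O'$ of $x_0$ in $\C^d$. Note that $O'$ does not depend
on $k$.

\begin{lemma} \label{l:extension}
Let $U$ be an entire family on $\B(x_0,\delta)$ and let $\delta<R<\infty$. Assume that, for
all $k$ in a non-polar set, $U(\cdot,k)$ extends to a solution of $(\Delta+k^2)u=0$ on
$\B(x_0,R)$. Then $U$ extends to an entire family on $\B(x_0,R)$.
\end{lemma}
\proof
We can take $x_0=0$. The function $H(x,t,k):=e^{kt}U(x,k)$ is harmonic in $(x,t)$ on the ball
of radius $\delta$ in $\R^{d+1}$. Write $H=\sum_{l\geq0}H_l$, where $H_l(\cdot,k)$ is a
homogeneous harmonic polynomial of degree $l$. Its coefficients are entire in $k$. The
functions
$$\Phi_l(k):=\frac1l\log\|H_l(\cdot,k)\|_{L^2(\Sb^d)},\qquad l\geq1,$$
are subharmonic on $\C$. By orthogonality, for $r<\delta$,
$$r^l\|H_l(\cdot,k)\|_{L^2(\Sb^d)}\leq\|H(r\,\cdot,k)\|_{L^2(\Sb^d)}.$$
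So the $\Phi_l$ are locally uniformly bounded above, and $\Phi:=\limsup\Phi_l$ is at most
$-\log\delta$ on $\C$. In the same way, $\Phi\leq-\log R$ on the given non-polar set.

By the Brelot--Cartan theorem, the upper semi-continuous regularization $\Phi^*$ is
subharmonic and equals $\Phi$ outside a polar set, see \cite[Th.~3.4.3]{Ransford}. Being
bounded above on $\C$, it is constant. Therefore $\Phi\leq\Phi^*\leq-\log R$ everywhere.
By Hartogs' lemma, which is part of the same theorem, $\max(\Phi_l,-\log R)$ tends to
$-\log R$ locally uniformly.

On spherical harmonics of degree $l$, the uniform norm is bounded by the $L^2$ norm times a
polynomial in $l$. Hence $\sum H_l$ converges locally uniformly for $\|(x,t)\|<R$ and
$k\in\C$. The sum is harmonic in $(x,t)$ and satisfies $\partial_tH=kH$ by analyticity. Its
restriction to $t=0$ is the required family.
\endproof

\section{The total field at complex wave numbers} \label{s:field}

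From now on, $K$ and $\omega$ are fixed. After a rotation and a dilation, we have
$\omega=(1,0,\ldots,0)$ and $K\subset\B(0,\frac12)$. In this section, we continue the total
field to all $k\in\C$ and describe it at complex points far behind the obstacle.

Let $R(k):=(-\Delta_G-k^2)^{-1}$ for $\Im k>0$, where $\Delta_G$ is the Dirichlet Laplacian
on $G$. The restriction of $H^1_0(G)$ to bounded sets embeds compactly in $L^2$. So
$-\Delta_G$ is a black box operator, and $R(k)$ continues meromorphically to $\C$ as an
operator from compactly supported $L^2$ functions to functions which are locally in the
domain of $\Delta_G$, see \cite[Th.~4.4]{DZ}.

Choose a real function $\chi\in C_c^\infty(\B(0,1))$ equal to 1 near
$\overline\B(0,\frac12)$. Define
$$u_k:=(1-\chi)e^{ikx_1}-R(k)[\Delta,\chi]e^{ikx_1},\qquad
v_k:=u_k-e^{ikx_1},\qquad g_k:=[\Delta,\chi]v_k.$$
These functions are meromorphic in $k\in\C$. The function $u_k$ solves $(\Delta+k^2)u_k=0$
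in $G$ with the Dirichlet condition, and $g_k$ is supported in $\B(0,1)$. We have
\begin{equation} \label{e:repr}
(1-\chi)v_k=\Gamma_k*g_k.
\end{equation}
Indeed, for $\Im k>0$ both sides are $L^2$ solutions of $(-\Delta-k^2)v=g_k$ on $\R^d$, and
the identity extends to the other values of $k$.

\begin{lemma} \label{l:field}
The family $u_k$ has the following properties.
\begin{enumerate}
\item[{\rm (a)}] It has no pole with $\Im k\geq0$. For $k>0$, it is the total field of $K$.
\item[{\rm (b)}] For real $k$, we have $u_{-k}=\overline{u_k}$ and $u_k$ tends to $0$ at every
point of $\partial G$. Moreover, $u_0>0$ on $G$.
\item[{\rm (c)}] For $\Im k>0$, we have $\|g_k\|_{L^1}\lesssim1$ if $|k|\leq1$ and
$\|g_k\|_{L^1}\lesssim e^{2|k|}(1+1/\Im k)$ if $|k|\geq1$.
\end{enumerate}
\end{lemma}
\proof
(a) There is no pole with $\Im k>0$. Suppose that $k_0$ is a real pole and let $v$ be the
leading Laurent coefficient of $v_k$ at $k_0$. It solves the homogeneous Dirichlet problem in
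$G$. By (\ref{e:repr}), outside $\B(0,1)$ it is the convolution of $\Gamma_{k_0}$ with a
compactly supported function. If $k_0\neq0$, Green's formula shows that its flux through
large spheres is zero. Then $v=0$ near infinity by Rellich's lemma, and $v=0$ in $G$ because
$G$ is connected. If $k_0=0$, then $v=O(\|x\|^{2-d})$ and $\nabla v=O(\|x\|^{1-d})$, so
Green's formula gives $\nabla v=0$ and $v=0$. This is a contradiction. For $k>0$, the
radiation condition follows from (\ref{e:repr}).

\medskip\noindent
(b) The definition gives $\overline{u_k}=u_{-\bar k}$ for $\Im k>0$, and hence for real $k$.
The function $\chi u_k$ is the Green potential of $k^2\chi u_k-[\Delta,\chi]u_k$ in
$G\cap\B(0,1)$. The Green function is dominated by the Newtonian kernel, so by iteration
$\chi u_k$ is bounded. The Green potential of a bounded function tends to 0 at regular
boundary points. Finally, $u_0$ is real and harmonic, and it tends to 0 on $\partial G$ and
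to 1 at infinity. It is positive by the maximum principle.

\medskip\noindent
(c) The first bound follows from (a). Let $|k|\geq1$ and $\phi:=[\Delta,\chi]e^{ikx_1}$. The
distance from $k^2$ to $[0,\infty)$ is at least $|k|\Im k$. Therefore, in $L^2$ norms,
$$\|R(k)\phi\|\leq\frac{\|\phi\|}{|k|\Im k}\quad\mbox{and}\quad
\|\nabla R(k)\phi\|^2\leq|k|^2\|R(k)\phi\|^2+\|\phi\|\,\|R(k)\phi\|
\leq\frac{2\|\phi\|^2}{(\Im k)^2}\cdot$$
Both $\|\phi\|$ and $\|\chi e^{ikx_1}\|_{H^1}$ are $\lesssim|k|e^{|k|}$. Since
$v_k=-\chi e^{ikx_1}-R(k)\phi$ and $[\Delta,\chi]$ has order 1, the second bound follows.
\endproof

Let $f$ be an entire function whose zeros are the poles of $u_k$, with the same orders. It
does not vanish for $\Im k\geq0$, and
$$U(x,k):=f(k)u_k(x)$$
is an entire family on $G$.

We now introduce complex polar coordinates around the forward direction. Define
$$W:=\Big\{(\sigma,\eta)\in\C\times\C^{d-1}:\ 0<|\sigma|<\frac1{10},\ \|\eta\|<\frac12\Big\}$$
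and
$$\theta:=\big(\sqrt{1-\eta\cdot\eta},\,\eta\big),\qquad z:=\frac\theta\sigma,\qquad
\psi:=\frac{1-\sqrt{1-\eta\cdot\eta}}\sigma\cdot$$
We have $z\cdot z=\sigma^{-2}$ and $\Re(\sigma z_1)>0$. So $(\sigma,\eta)\mapsto z$ is
injective, and it maps $W$ biholomorphically onto a connected open subset of $\C^d$. When
$\sigma>0$ and $\eta$ is real, $z$ is a point of $G$ with $\|z\|=1/\sigma$ and
$\psi=\|z\|-z_1$.

\begin{lemma} \label{l:w}
There is a function $w_k$ on $W$ such that $f(k)w_k$ is holomorphic on $W\times\C$ and
\begin{equation} \label{e:U}
U(z,k)=f(k)e^{ik/\sigma}\big(e^{-ik\psi}+w_k(\sigma,\eta)\big)
\end{equation}
when $\sigma>0$ and $\eta$ is real. If $f(k)\neq0$, it satisfies on $W$
\begin{equation} \label{e:w}
|w_k(\sigma,\eta)|\lesssim|\sigma|\,e^{4|k|}\,\|g_k\|_{L^1}.
\end{equation}
\end{lemma}
\proof
For $y\in\B(0,1)$, define $q:=\sqrt{1-2\sigma\theta\cdot y+\sigma^2\|y\|^2}$. Since
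$\|\theta\|^2\leq3/2$, we have $|q^2-1|\leq3|\sigma|$. So $q$ is holomorphic on $W$ and
$|q-1|\leq3|\sigma|$. When $\sigma>0$ and $\eta$ is real, $\|z-y\|=q/\sigma$. By
(\ref{e:Gamma}) and (\ref{e:repr}), the identity (\ref{e:U}) holds with
$$w_k(\sigma,\eta):=\int e^{ik(q-1)/\sigma}\Big(\frac\sigma q\Big)^{d-2}
P\Big(\frac{kq}\sigma\Big)g_k(y)\,dy.$$
The exponential is bounded by $e^{3|k|}$. As $d-2-\deg P=(d-1)/2\geq1$, the product of the
next two factors is $\lesssim|\sigma|(1+|k|)^{\deg P}$. This gives (\ref{e:w}).
\endproof

For $k\notin\R$, put
$$L(k):=6+\log\Big(1+\frac1{|\Im k|}\Big).$$
By (\ref{e:w}) and Lemma \ref{l:field}(c), we can fix a constant $0<\epsilon\leq1/150$ such
that
\begin{equation} \label{e:w_bis}
|w_k(\sigma,\eta)|\leq e^{L(k)|k|}\quad\mbox{when}\quad|\sigma|\leq\epsilon
\quad\mbox{and}\quad\Im k>0.
\end{equation}
We will not need any uniform estimate in the lower half-plane.

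\section{Nodal sets of the continued field} \label{s:zeros}

This section is devoted to Theorem \ref{t:main_2}. We prove its first assertion for all the
analytic continuations of $U$, since this will be needed for Theorem \ref{t:main_1}.

Consider the sheaf on $\C^d$ whose sections over an open set $O$ are the holomorphic
functions on $O\times\C$. Its space of germs is Hausdorff, and its projection $p$ to $\C^d$
is a local homeomorphism. We identify each point of $G$ with the germ of $U$ at this point.
Let $M$ be the connected component of the space of germs which contains $G$. It is a complex
manifold of dimension $d$, and it has a countable basis by the Poincar\'e--Volterra theorem.
The function $U$ extends tautologically to a holomorphic function on $M\times\C$, which still
solves the Helmholtz equation in the coordinates given by $p$.

The right-hand side of (\ref{e:U}) is holomorphic on $W\times\C$ and $W$ is connected. Its
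germs identify $W$ with an open subset of $M$, on which (\ref{e:U}) holds.

Define
$$\Sigma:=\big\{(z,k)\in M\times\C:\ U(z,k)=U(z,-k)=0\big\}.$$
This is a proper analytic subset of $M\times\C$. Let $Z$ be the union of its irreducible
components of codimension 1. It is a hypersurface, invariant under $k\mapsto-k$. By
(\ref{e:U}), every point $(\sigma,\eta,k)$ of $Z\cap(W\times\C)$ satisfies
\begin{equation} \label{e:on_Z}
w_k=-e^{-ik\psi}\ \mbox{ if } f(k)\neq0,\qquad\qquad
w_kw_{-k}=1\ \mbox{ if } f(k)f(-k)\neq0.
\end{equation}

\begin{proposition} \label{p:vertical}
We have $Z=Z_0\times\C$ for some subset $Z_0$ of $M$.
\end{proposition}

Let $\mathcal B$ be the open ball of center $(1,0,\ldots,0)$ and radius $1/10$ in $\C^{d-1}$.
For $b\in\mathcal B$, we have $|b\cdot b-1|\leq0.21$. We look at the points of $W$ with
$\eta=\sigma b$, that is, with $(z_2,\ldots,z_d)=b$.

\begin{lemma} \label{l:key}
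Let $b\in\mathcal B$ and let $k\notin\R$ be such that $f(k)f(-k)\neq0$. If
$0<|\sigma_0|<1/10$ and $(\sigma_0,\sigma_0b,k)\in Z$, then
$|\sigma_0|\geq\epsilon/(3L(k))$.
\end{lemma}
\proof
By the symmetry of $Z$, we can assume that $\Im k>0$. Write $L:=L(k)$. We can also assume
that $|\sigma_0|\leq\epsilon/L$. Consider
$$X:=\Big\{(\sigma,t)\in\C^2:\ 0<|\sigma|<\frac1{10},\ |t|<\frac13,\
(\sigma,tb,k)\in Z\Big\}.$$
This set is locally defined by one holomorphic equation in two variables, so it has no
isolated point. On $X$ we have $w_kw_{-k}=1$, while $w_kw_{-k}=O(|\sigma|^2)$ by (\ref{e:w}).
Hence $|\sigma|$ is bounded below on $X$ by a positive number which depends on $k$. It
follows that $X$ is a closed analytic subset of the full bidisc
$\D(\frac1{10})\times\D(\frac13)$.

Let $Q$ be the closed bidisc $\{|\sigma|\leq\epsilon/L,\ |t|\leq1/4\}$. The first identity
in (\ref{e:on_Z}) and the bound (\ref{e:w_bis}) give
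$$\Im(k\psi)=\log|w_k|\leq L|k|\quad\mbox{on}\quad X\cap Q.$$
The number $\psi_*:=2iL|k|/k$ satisfies $\Im(k\psi_*)=2L|k|$. Therefore
$|\psi-\psi_*|\geq L$ on $X\cap Q$. So the holomorphic function
$$h(\sigma,t):=\sigma(\psi-\psi_*)=1-\sqrt{1-t^2\,b\cdot b}-\sigma\psi_*$$
satisfies $|h|\geq L|\sigma|>0$ on $X\cap Q$.

We bound $h$ from below on $X\cap\partial Q$. If $|\sigma|=\epsilon/L$, the last inequality
gives $|h|\geq\epsilon$. If $|t|=1/4$, then
$$|h|\geq\frac{|t^2\,b\cdot b|}{|1+\sqrt{1-t^2\,b\cdot b}|}-2\epsilon
\geq\frac1{50}-2\epsilon\geq\epsilon.$$
Since $X$ is analytic and has no isolated point, the maximum of $|1/h|$ on the compact set
$X\cap Q$ is attained on $\partial Q$, by the maximum principle on analytic sets
\cite{Chirka}. Hence $|h|\geq\epsilon$ on $X\cap Q$. The point $(\sigma_0,\sigma_0)$ belongs
to this set, so
$$\epsilon\leq|h(\sigma_0,\sigma_0)|\leq|\sigma_0^2\,b\cdot b|+2L|\sigma_0|
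\leq3L|\sigma_0|.$$
This is the desired inequality.
\endproof

\noindent
{\bf Proof of Proposition \ref{p:vertical}.}
The bound in Lemma \ref{l:key} degenerates near the real axis. We remove this defect by
subharmonicity. For $b\in\mathcal B$, define
$$Y_b:=\Big\{(k,\sigma)\in\C\times\D\Big(\frac1{10}\Big):\ \sigma\neq0,\
(\sigma,\sigma b,k)\in Z\Big\}.$$
When $\eta=\sigma b$, we have $\psi=O(|\sigma|)$. By (\ref{e:w}) and Lemma
\ref{l:field}(a), the function $e^{-ik\psi}+w_k$ then tends to 1 as $\sigma\to0$, uniformly
for $k$ in compact subsets of $\{\Im k\geq0\}$. In view of (\ref{e:on_Z}) and of the symmetry
of $Z$, the set $Y_b$ has no accumulation point on $\C\times\{0\}$. So it is a hypersurface
of $\C\times\D(\frac1{10})$ disjoint from $\C\times\{0\}$.

Let $r_b(k)$ be the radius associated to $Y_b$ in Lemma \ref{l:radius}. The function
$-\log r_b$ is subharmonic on $\C$. By Lemma \ref{l:key},
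$$-\log r_b(k)\leq\log\frac{3L(k)}\epsilon\quad\mbox{for almost every } k\in\C.$$
The mean value of the right-hand side on a disc of radius 1 is bounded by a constant $A$
independent of the center. Hence $r_b(k)\geq e^{-A}$ for all $k\in\C$ and $b\in\mathcal B$.
In other words, $Z$ is disjoint from $M'\times\C$, where
$$M':=\big\{(\sigma,\sigma b):\ 0<|\sigma|<e^{-A},\ b\in\mathcal B\big\}.$$
This is a non-empty open subset of $M$. We conclude with Lemma \ref{l:vertical}.
\hfill $\square$

\bigskip

We return to real points. Let $\tG$ be the connected component of $p^{-1}(\R^d)\cap M$ which
contains $G$. It is a real analytic manifold of dimension $d$. Define the closed set
$$N:=\big\{y\in\tG:\ U(y,k)=0\ \mbox{ for all } k\in\C\big\}.$$
Since $u_0>0$, it is disjoint from $G$.

\begin{proposition} \label{p:nodal}
There is a countable set $E_0\subset(0,\infty)$ such that, for $k\in(0,\infty)\setminus E_0$,
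the zero set of $U(\cdot,k)$ in $\tG\setminus N$ has dimension at most $d-2$.
\end{proposition}
\proof
Let $\Sigma_1,\Sigma_2,\ldots$ be the irreducible components of $\Sigma$ which are not
contained in $Z$. They have complex dimension at most $d-1$. Let $E_0$ be the set of $k>0$
such that some $\Sigma_j$ is contained in $M\times\{k\}$. Fix $k>0$ outside $E_0$. Then each
slice $\Sigma_j\cap(M\times\{k\})$ has complex dimension at most $d-2$. Its points in $\tG$
form a real analytic set of dimension at most $d-2$, because $\tG$ is totally real in $M$.

By Lemma \ref{l:field}(b) and analytic continuation, the functions $U(\cdot,k)/f(k)$ and
$U(\cdot,-k)/f(-k)$ are complex conjugate on $\tG$. So if $y\in\tG$ and $U(y,k)=0$, then
$(y,k)\in\Sigma$. If this point belongs to $Z$, Proposition \ref{p:vertical} gives $y\in N$.
Otherwise, it belongs to one of the above slices.
\endproof

We recall three facts from classical potential theory, see \cite{ArmitageGardiner}. A subset
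of $\R^d$ of dimension at most $d-2$ has zero Newtonian capacity. A relatively closed set of
zero capacity does not disconnect a connected open set. A boundary point of an open set is
irregular if, near this point, the complement has zero capacity.

\begin{lemma} \label{l:removal}
Let $K'$ be an obstacle with total field $u'$ at some $k>0$. Let $O\subset\R^d$ be a
connected open set and let $h:O\to\C$ be a real analytic function whose zero set $S$ has
dimension at most $d-2$. If $h=u'$ on a non-empty open subset of $O\setminus K'$, then
$O\cap K'=\varnothing$.
\end{lemma}
\proof
We have $h=u'$ on a connected component $O'$ of $O\setminus K'$. The set $O\cap\partial O'$
is contained in $\partial K'$, where $u'$ tends to 0. So it is contained in $S$. The set
$O\setminus S$ is connected, it meets $O'$ and it does not meet $\partial O'$. Hence it is
contained in $O'$, and $O\cap K'\subset S$. Any point of $O\cap K'$ would then be an
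irregular boundary point of $\R^d\setminus K'$. As $K'$ is an obstacle, there is no such
point.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_2}.}
Let $k\in(0,\infty)\setminus E_0$. Assertion (a) follows from Proposition \ref{p:nodal},
since $G\subset\tG\setminus N$. Let $K'$ be as in (b), with exterior $G'$ and total field
$u'$. By Rellich's lemma, $u'=u_k$ near infinity. Lemma \ref{l:removal}, applied to $O:=G$
and $h:=u_k$, gives $K'\subset K$. We also get $u'=u_k$ on $G$.

For (c), suppose that $K'\neq K$. As $G'$ is connected, $T:=\partial G\cap G'$ is a non-empty
open subset of $\partial G$. The function $\Re u'$ is real analytic on $G'$, is not
identically zero and vanishes on $T$. Let $m\geq1$ be its least vanishing order at the points
of $T$, attained at $x_0$. Some derivative of order $m-1$ of $\Re u'$ vanishes on $T$ and has
non-zero gradient at $x_0$. So near $x_0$ the Lipschitz hypersurface $T$ is contained in a
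real analytic hypersurface, and it is open there by invariance of domain. This contradicts
the hypothesis.
\hfill $\square$

\section{Uniqueness for generic wave numbers} \label{s:generic}

We now prove Theorem \ref{t:main_1}. It remains to exclude competitors which are strictly
contained in $K$. For such a competitor, $u_k$ continues into $K$. We first show that,
outside a polar set of wave numbers, any continuation of $u_k$ comes from a continuation of
the whole family $U$.

Choose a dense sequence $(y_n)$ in $\tG$. Let $B_n$ be the largest ball of center $p(y_n)$,
possibly equal to $\R^d$, to which the germ $y_n$ extends as an entire family. Denote this
family by $U_n$. Its germs define a continuous section $s_n:B_n\to\tG$ of $p$. By density,
the open sets $s_n(B_n)$ cover $\tG$. We introduce three sets of positive wave numbers.

\begin{itemize}
\item $E_1$ is the set of $k$ such that, for some $n$, the function $U_n(\cdot,k)$ extends to
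a solution of $(\Delta+k^2)u=0$ on a strictly larger concentric ball. It is polar by Lemma
\ref{l:extension}, applied with rational radii.

\item $E_2$ is the set of $k$ such that, for some $m$ and $n$, the function $U_m-U_n$
vanishes on $(B_m\cap B_n)\times\{k\}$ but not on $(B_m\cap B_n)\times\C$. It is countable,
since a non-zero entire function has countably many zeros.

\item $E_3$ is the set of $k$ such that $k^2$ is a Dirichlet eigenvalue of $-\Delta$ on
$p(C)$, for some connected component $C$ of $\tG\setminus N$ with $p(C)$ bounded. It is
countable, since $\tG\setminus N$ has countably many components.
\end{itemize}

The set $E:=E_0\cup E_1\cup E_2\cup E_3$ is polar and depends only on $K$ and $\omega$.

\begin{lemma} \label{l:lift}
Let $k\in(0,\infty)\setminus E$. Let $G'\subset\R^d$ be a connected open set containing $G$.
Assume that $u_k$ extends to a solution $u'$ of $(\Delta+k^2)u'=0$ on $G'$. Then there is a
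continuous section $s:G'\to\tG$ of $p$, equal to the inclusion on $G$, such that
$$U(s(x),k)=f(k)u'(x)\quad\mbox{for}\quad x\in G'.$$
\end{lemma}
\proof
Let $\mathcal S$ be the set of $y\in\tG$ such that $p(y)\in G'$ and
$U(\cdot,k)=f(k)\,u'\circ p$ near $y$ in $\tG$. It is open and contains $G$. We show that $p$
is a bijection from $\mathcal S$ onto $G'$. Its inverse is then the required section.

Suppose that $y,y'\in\mathcal S$ lie over the same point $x$. Write $y=s_m(x)$ and
$y'=s_n(x)$. Then $U_m(\cdot,k)=U_n(\cdot,k)$ near $x$, hence on the connected set
$B_m\cap B_n$. As $k\notin E_2$, the families $U_m$ and $U_n$ agree there. So $y=y'$.

The set $p(\mathcal S)$ is open and non-empty. We check that it is closed in $G'$. Let
$x\in G'$ be in its closure and choose $r>0$ with $\B(x,3r)\subset G'$. There is an $n$ such
that $y_n\in\mathcal S$ and $\|p(y_n)-x\|<r$. The function $f(k)u'$ is a solution on
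$\B(p(y_n),2r)$ which agrees with $U_n(\cdot,k)$ near the center. As $k\notin E_1$, this ball
is contained in $B_n$, and the two functions agree on it. Hence $s_n(x)\in\mathcal S$. Since
$G'$ is connected, $p(\mathcal S)=G'$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_1}.}
Let $k\in(0,\infty)\setminus E$. Let $K'$ be an obstacle with the same far-field pattern as
$K$ at $k$. Denote by $G'$ its exterior and by $u'$ its total field. We have seen that
$G\subset G'$ and that $u'=u_k$ on $G$. Let $s$ be the section given by Lemma \ref{l:lift}.
We assume that $G'\neq G$ and we will show that $k\in E_3$.

The set $T:=\partial G\cap G'$ is not empty. For every real $\kappa$, the function $u_\kappa$
tends to 0 on $\partial G$. So for $x\in T$ the entire function $U(s(x),\cdot)$ vanishes on
$\R$, and we obtain
\begin{equation} \label{e:T}
s(T)\subset N.
\end{equation}
The function $U(s(\cdot),0)/f(0)$ is real and harmonic on $G'$. It is positive on $G$ and
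vanishes on $T$. By the maximum principle, it is negative at some point $x_*\in G'$. We have
$x_*\notin G$ and $s(x_*)\notin N$. Let $\Omega$ be the connected component of
$G'\setminus s^{-1}(N)$ which contains $x_*$. By (\ref{e:T}), it does not meet $\partial G$.
Hence $\Omega\subset K$, and $\Omega$ is bounded.

We claim that $s(\Omega)$ is a connected component of $\tG\setminus N$. It is connected and
open, so we only need to check that it is closed in $\tG\setminus N$. Let
$y\in\tG\setminus N$ be in its closure. Choose a ball $O$ of center $p(y)$ and a continuous
section $s':O\to\tG\setminus N$ through $y$. The open set $s'(O)$ meets $s(\Omega)$, so
$s'=s$ on a non-empty open subset of $O\cap\Omega$. There, the function
$h:=U(s'(\cdot),k)/f(k)$ is equal to $u'$. By Proposition \ref{p:nodal}, the zero set of $h$
in $O$ has dimension at most $d-2$. Lemma \ref{l:removal} gives $O\subset G'$. Two continuous
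sections over a connected set which agree at one point are equal. So $s=s'$ on $O$. It
follows that $O\subset\Omega$ and $y\in s(\Omega)$. The claim is proved.

The boundary of $\Omega$ is contained in $\partial G'\cup s^{-1}(N)$. So $u'$ is continuous
on $\overline\Omega$ and vanishes on $\partial\Omega$. As it also belongs to $H^1(\Omega)$,
it belongs to $H^1_0(\Omega)$. By analyticity, it is not identically zero on $\Omega$. Thus
$k^2$ is a Dirichlet eigenvalue of the bounded open set $\Omega=p(s(\Omega))$. This means
that $k\in E_3$, a contradiction. We conclude that $K'=K$.
\hfill $\square$

\end{document}
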